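\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[boxed]{algorithm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fs}[1]{\norm{#1}_F^2}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tm}{\operatorname{tm}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\one}{\mathbf 1}

\title{Sublinear-Time Low-Rank Approximation of Arbitrary Matrices,\\ Up to a Few Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sublinear-time low-rank approximation is known for special classes of matrices, such as distance matrices and positive semidefinite matrices. For general matrices it is impossible, because a large entry can escape any algorithm that does not read most of the input.

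We show that a small set of entries is the only obstacle. Given an \emph{arbitrary} real $n\times n$ matrix $A$, our algorithm runs in time $\tilde O(n)\cdot\poly(k,1/\epsilon)$ and returns a rank-$k$ matrix whose squared error, summed over all but $n$ of the $n^2$ entries, is at most $(1+\epsilon)\fs{A-A_k}$. If $\epsilon$ is constant and an additive error of $\fs A/\poly(n)$ is allowed, then reading $\tilde O(nk+n^2k/s)$ entries suffices to leave out only $s$. We prove that this is optimal up to logarithmic factors.

For distance matrices, no entries have to be left out. Indyk, Vakilian, Wagner and Woodruff (COLT 2019) obtained excess error $\epsilon\fs A$ from $O(nk/\epsilon)$ entries. For $k/\epsilon^3\le n$, we reduce the excess error to $\epsilon\fs{A-A_k}+\frac{\epsilon}{n}\fs A$ with the same number of entries up to logarithmic factors, and we show that the new additive term is nearly optimal.
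\end{abstract}

\section{Introduction}

A rank-$k$ approximation of an $n\times m$ matrix $A$ is described by $(n+m)k$ numbers, and one would like to find it by reading about that many entries. The standard goal is a rank-$k$ matrix $B$ with $\fs{A-B}\le(1+\epsilon)\fs{A-A_k}$, where $A_k$ is the optimal rank-$k$ approximation. For general matrices this takes $\Omega(nm)$ queries, as the algorithm must locate the only nonzero entry of an otherwise zero matrix. Research has therefore concentrated on inputs whose structure prevents large entries from hiding. These include incoherent matrices~\cite{CR09}, positive semidefinite (PSD) matrices~\cite{MW17,BCW20}, and distance matrices.

\begin{definition}[distance matrix]
We call $A\in\R^{n\times m}$ a \emph{distance matrix} if $A_{ij}=\mathrm d(x_i,y_j)$ for some points $x_1,\dots,x_n,y_1,\dots,y_m$ of a metric space.
\end{definition}

Bakshi and Woodruff~\cite{BW18} gave the first sublinear algorithm for distance matrices, with the additive guarantee
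\begin{equation}\label{eq:add}
\fs{A-B}\le\fs{A-A_k}+\epsilon\fs A .
\end{equation}
They also showed that relative error requires $\Omega(nm)$ queries for this class. Indyk, Vakilian, Wagner and Woodruff~\cite{IVWW19} achieved~\eqref{eq:add} with $O((n+m)k/\epsilon)$ queries and proved a matching lower bound. The additive term is a serious limitation: when $A$ is close to rank $k$, it is much larger than the optimal error.

The hidden-entry example shows that a sublinear algorithm must be wrong about \emph{some} entries. It does not show that the algorithm must be wrong about many, or that it must lose accuracy on the rest. We ask how much of an arbitrary matrix can be approximated to relative error.

\begin{definition}[trimmed error]
For a matrix $X$, let $\norm X_{F,-s}^2$ be the sum of the squares of its entries after the $s$ entries of largest magnitude are discarded.
\end{definition}

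\subsection{Our results}

Our main theorem makes no assumption on the input.

\begin{theorem}[arbitrary matrices]\label{thm:main}
Let $1\le s\le nm$, $0<\epsilon\le1$ and $0\le\xi\le\frac12$. There is a randomized algorithm that, for any $A\in\R^{n\times m}$, reads
\[
\tilde O\left(\Big(n+m+\frac{nm}{\epsilon s}\Big)\cdot\frac{k}{\epsilon^2}\cdot\min\Big\{\log\frac1\xi,\ k^3\Big\}\right)
\]
entries, runs in time $\tilde O(n+m+nm/s)\cdot\poly(k,1/\epsilon)$, and returns $V\in\R^{n\times k}$ and $U\in\R^{k\times m}$ such that, with probability at least $0.99$,
\begin{equation}\label{eq:main}
\norm{A-VU}_{F,-s}^2\le(1+\epsilon)\fs{A-A_k}+\xi\fs A .
\end{equation}
\end{theorem}

For $n=m=s$ and $\xi=0$, this is pure relative error in near-linear time on all but a $1/n$ fraction of the entries. The cost does not depend on the magnitudes of the entries or on a condition number. For $\xi=1/\poly(nm)$, the number of queries is nearly linear in $k$ as well.

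For distance matrices the exceptional entries can be charged for, which yields a bound in the ordinary Frobenius norm.

\begin{theorem}[distance matrices]\label{thm:dist}
Let $0<\epsilon,\delta\le1$. There is a randomized algorithm that, for any distance matrix $A\in\R^{n\times m}$, reads $\tilde O\big((n+m)k/\epsilon+k/\delta+k^2/\epsilon^4\big)$ entries, runs in expected time $\tilde O(n+m+1/\delta)\cdot\poly(k,1/\epsilon)$, and returns $V\in\R^{n\times k}$ and $U\in\R^{k\times m}$ such that, with probability at least $0.95$,
\begin{equation}\label{eq:dist}
\fs{A-VU}\le(1+\epsilon)\fs{A-A_k}+\delta\fs A .
\end{equation}
The same holds for any matrix with entries in $[-1,1]$, with $\delta nm$ in place of $\delta\fs A$.
\end{theorem}

The additive term $\delta\fs A$ now costs $k/\delta$ queries, compared with $(n+m)k/\delta$ in~\cite{IVWW19}. Thus we may take $\delta=\epsilon/(n+m)$ at essentially no extra cost. This gives relative error for every distance matrix with $\fs{A-A_k}\ge\fs A/(n+m)$. It also does so for the adjacency matrix of every $n$-vertex graph with $\fs{A-A_k}\ge n$.

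One lower bound complements both theorems.

\begin{theorem}[lower bound]\label{thm:lb}
Let $2\le k\le\min(n,m)$ and $1\le s\le nm/20$. Consider a randomized adaptive algorithm that, for every $A\in\{1,2\}^{n\times m}$ of rank at most $k$, outputs with probability at least $2/3$ a matrix $B$ such that $|A_{ij}-B_{ij}|<\frac12$ for all but $2s$ entries. It must read $\Omega(\min\{nm,\ (n+m+nm/s)k\})$ entries in the worst case, whatever the rank of $B$.
\end{theorem}

On these inputs, \eqref{eq:main} with $\xi\le s/(16nm)$ implies the guarantee in Theorem~\ref{thm:lb}. So for constant $\epsilon$ and polynomially small $\xi$, Theorem~\ref{thm:main} is optimal in $n,m,k$ and $s$ up to logarithmic factors.

Matrices with entries in $\{1,2\}$ are distance matrices. Taking $s=\lceil8\delta nm\rceil$ therefore shows that~\eqref{eq:dist} requires $\Omega(\min\{nm,k/\delta\})$ queries for $\delta$ below a small constant. When $\delta\le\epsilon$, $m\le n$ and $k/\epsilon=O(\min(m,n^{1/3}))$, it also requires $\Omega((n+m)k/\epsilon)$ queries, by \cite[Theorem 1.3]{IVWW19}. In that range the term $k^2/\epsilon^4$ is dominated, so Theorem~\ref{thm:dist} is tight in all parameters up to logarithmic factors.

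We do not know whether the dependence on $\epsilon$ in Theorem~\ref{thm:main} is optimal, or whether the factor $k^3$ is needed for $\xi=0$. Note also that the benchmark in~\eqref{eq:main} is the untrimmed optimum, so this is not a result on robust PCA.

\paragraph{Earlier work on general matrices.}
The closest result we know is the partial completion theorem of Kelner, Li, Liu, Sidford and Tian~\cite{KLLST23}. From $n^{1+o(1)}k$ random entries of a noisy $n\times n$ matrix of rank $k$, they compute a matrix of rank $kn^{o(1)}$ that is accurate to the order of the noise on $99\%$ of the rows and columns. Theorem~\ref{thm:main} has rank $k$, has approximation factor $1+\epsilon$, and leaves out $n$ entries rather than a constant fraction of $n^2$. In exchange, our queries are adaptive. This is unavoidable: if a constant number of random rows of the zero matrix are replaced by a common random sign vector, then $o(n^2)$ non-adaptive queries reveal almost none of that vector. Adaptive queries were used for completion and approximation by Krishnamurthy and Singh~\cite{KS14}, under one-sided incoherence assumptions.

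\subsection{Our techniques}

\paragraph{Upper bound.}
Adaptive sampling~\cite{FKV04,DRVW06} improves an approximation by reading a row chosen in proportion to its squared residual. Randomly pivoted LU~\cite{GW26} does the same with entries. Neither distribution can be sampled in sublinear time for a general matrix. We use a crude substitute: probe $M$ random entries, and select one of them in proportion to its squared residual. This can miss rows that carry almost all of the error, so the usual analysis fails.

One inequality survives. The probability that the probes report an error above $\lambda$ and that row $i$ is selected is at most the error in row $i$ divided by $\lambda$. We may therefore treat the sampler as an adversary who can hide rows but cannot exaggerate them. Rescale the selected row so that our current subspace has loss $1$ on it. The optimal subspace then has expected loss about $\fs{A-A_k}/\lambda$ or less. An online PCA algorithm cannot lose much more than the optimum for long, so in some round the probes report a nearly optimal error. Such a report certifies the error outside $\tilde O(nm/(\epsilon M))$ entries.

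We play random rank-$k$ projections as in Warmuth and Kuzmin~\cite{WK08}. Since the rescaled rows have unbounded length, we use a log-determinant potential, which appears in a different form in bandit PCA~\cite{KN19}.

Each round also has to fit every row to the current subspace. Fresh samples for these regressions would cost an extra factor of $k$, while reused samples are correlated with the subspace. We give every row a private sample, which grows by $\tilde O(1)$ entries per round in the manner of online leverage sampling~\cite{CMP16}. A row cannot affect the subspace until it is selected, and from then on it is known exactly. A leave-one-out coupling, a device familiar from matrix completion~\cite{DC20}, makes this precise.

For distance matrices, the triangle inequality bounds every entry in terms of one row and one column, as in~\cite{IVWW19}. This makes the probes bounded, so trimming changes little. We then sharpen the dependence on $\epsilon$ by rejection sampling, which was applied to PSD matrices in~\cite{BEMT26}, followed by a two-sided projection in the style of~\cite{BCW20}.

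\paragraph{Lower bound.}
We hide $k-1$ small rectangles in a constant matrix. Finding one says nothing about the others, and missing half of them leaves too many wrong entries.

\section{Preliminaries}

Throughout, $1\le k\le\min(n,m)$ and $\OPT=\fs{A-A_k}$. We write $a_i$ and $b_i$ for the $i$th rows of $A$ and $B$, viewed as column vectors. For a symmetric matrix $X$, we obtain $X_+$ by replacing its negative eigenvalues with zero. The notation $\tilde O$ hides factors polylogarithmic in $n,m,1/\epsilon$ and $1/\delta$. Running times are in exact real arithmetic, with small eigenvalue problems and scalar equations counted as polynomial-time operations.

\begin{fact}[matrix Chernoff bound~\cite{Tro12}]\label{fact:chernoff}
Let $Z$ be the sum of a fixed PSD $r\times r$ matrix and independent random PSD matrices of spectral norm at most $\beta$. If $\E Z=I$, then $\Pr[Z\not\succeq\frac12I]\le re^{-1/(8\beta)}$.
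\end{fact}

The fixed term is covered by the usual statement, since it can be split into small pieces.

\begin{fact}[systematic sampling~\cite{Mad49}]\label{fact:sys}
If $f_1,\dots,f_r\in[0,1]$ sum to at most $k$, we can draw a set $S\subseteq[r]$ with $|S|\le k$ and $\Pr[\ell\in S]=f_\ell$ for every $\ell$.
\end{fact}

To do so, place consecutive intervals of lengths $f_\ell$ in $[0,k)$ and take those hit by a uniformly shifted copy of $\mathbb Z$.

For a random variable $w\ge0$ with finite support and for $\delta>0$, define the \emph{trimmed mean}
\[
\tm_\delta(w)=\max_{\theta\ge0}\big(\E\min(w,\theta)-\delta\theta\big).
\]
An empirical mean can fall far below $\E w$, but it is unlikely to fall much below the trimmed mean.

\begin{lemma}\label{lem:tail}
Let $\bar w$ be the average of $M$ independent copies of $w$, and let $0<\eta\le\frac12$. Then $\Pr[\bar w<(1-\eta)\tm_\delta(w)]\le e^{-\eta\delta M}$.
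\end{lemma}
\begin{proof}
Let $\theta$ attain the maximum. If $\theta=0$ there is nothing to prove. Otherwise put $v=\min(w,\theta)/\theta\in[0,1]$. The event implies that the $M$ copies of $v$ sum to less than $(1-\eta)M(\E v-\delta)$. By convexity,
\[
\E e^{-2\eta v}\le\exp\big(-(1-e^{-2\eta})\E v\big)\le\exp\big(-2\eta(1-\eta)\E v\big).
\]
Markov's inequality bounds the probability by $e^{-2\eta(1-\eta)\delta M}\le e^{-\eta\delta M}$.
\end{proof}

Our two upper bounds differ in how they probe the error, so we treat this step abstractly.

\begin{definition}[probing rule]
A \emph{probing rule} for $A$ consists of a distribution $\rho$ on $[n]$ and, for each $i\in[n]$ and $b\in\R^m$, a finitely supported random variable $w(i,b)\ge0$ that is generated by reading one entry of row $i$ and satisfies
\begin{equation}\label{eq:rule}
\rho_i\,\E\,w(i,b)\le\norm{a_i-b}^2 .
\end{equation}
A \emph{probe} of a matrix $B$ draws $i\sim\rho$ and has value $w_B=w(i,b_i)$.
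\end{definition}

In the \emph{uniform rule}, $\rho$ is uniform and $w(i,b)=nm(A_{ij}-b_j)^2$ for a uniformly random $j$. Choosing $\theta$ to be $nm$ times the $s$th largest squared entry of $A-B$ shows that, for this rule,
\begin{equation}\label{eq:trim}
\norm{A-B}_{F,-s}^2\le\tm_{s/(nm)}(w_B).
\end{equation}

\section{Algorithm}\label{sec:alg}

Fix $0<\epsilon,\delta\le1$ and $0<\xi\le\frac12$. Set $\eta=\epsilon/4$, $\zeta=\xi/2$, and
\[
T=\left\lceil\frac{1000(k\ln(1/\zeta)+1)}{\eta^2}\right\rceil,\qquad
M=\left\lceil\frac{\ln(1000T)}{\eta\delta}\right\rceil,\qquad
c=\left\lceil4000+8\eta\ln(1000nT^2)\right\rceil .
\]
Algorithm~\ref{alg:main} maintains a PSD matrix $G$, which determines a fractional projection $P=I-(I+G)^{-1}$ of trace at most $k$. Row $i$ owns a multiset $J_i$ of sampled columns, and $q_j$ is the total rate at which column $j$ has been sampled. Sums over $J_i$ count multiplicities.

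\begin{algorithm}[!t]
\caption{Low-rank approximation of an arbitrary matrix}\label{alg:main}
\textbf{Input:} Entry access to $A$ and a probing rule.
\textbf{Output:} A factored matrix of rank at most $k$.

\smallskip
Initialize $G=0\in\R^{m\times m}$, $q=0\in\R^m$, and $J_i=\emptyset$ for all $i$. For $t=1,\dots,T$:
\begin{enumerate}
\item Let $N=(I+G)^{-1}$. Write $P=I-N=\sum_{\ell=1}^rf_\ell u_\ell u_\ell^T$ with $f_\ell>0$ and orthonormal $u_\ell$. Let $H\in\R^{m\times r}$ have columns $\sqrt{f_\ell}\,u_\ell$, and denote its rows by $h_j^T$.
\item For each row $i$ that was selected earlier, set $z_i=H^Ta_i$. For each other row, set
\[
K_i=I-H^TH+\sum_{j\in J_i}\frac{h_jh_j^T}{q_j},\qquad z_i=K_i^{-1}\sum_{j\in J_i}\frac{A_{ij}h_j}{q_j}.
\]
If $K_i\not\succeq\frac12I$ (a \emph{failed check}), instead read row $i$ and use $z_i=H^Ta_i$ in this round.
\item Draw $S$ from $(f_\ell)$ by Fact~\ref{fact:sys}. Let the candidate $B_t$ have rows $b_i=\sum_{\ell\in S}z_{i\ell}u_\ell/\sqrt{f_\ell}$.
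\item Make $M$ independent probes of $B_t$. Their average value $\bar w_t$ is the \emph{score} of $B_t$. If $\bar w_t=0$, go to the next round.
\item Choose one probe with probability proportional to its value. \emph{Select} its row $a$ and read it.
\item Let $\pi_j=(Na)_j^2/\norm{Na}^2$ and $q\leftarrow q+c\pi$. Independently for each row $i$, draw $c$ independent columns from $\pi$, add them to $J_i$, and read these entries of row $i$.
\item Let $G'=G+\eta\,aa^T/(a^TNa)$. Set $G\leftarrow(G'-\nu I)_+$, where $\nu\ge0$ is the least value for which the new $G$ satisfies $\tr(I-(I+G)^{-1})\le k$.
\end{enumerate}
Return a candidate of smallest score.
\end{algorithm}

A zero row has $b_i=0$, so by~\eqref{eq:rule} it is never selected. Hence Steps 6 and 7 are well defined, and we omit zero rows from all sums below.

\begin{theorem}\label{thm:master}
For every $A$ and every probing rule, the following holds with probability at least $0.99$. Algorithm~\ref{alg:main} reads at most $T(m+cn+M)$ entries, and its output $B$ satisfies
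\[
\tm_\delta(w_B)\le(1+\epsilon)\OPT+\xi\fs A .
\]
\end{theorem}

\subsection{Updating the Subspace}

Call $N^*$ a \emph{comparator} if $0\prec N^*\preceq I$ and $\tr(I-N^*)\le k$. Its potential function is
\[
\Phi(G)=\tr\big(N^*(I+G)\big)-\ln\det\big(N^*(I+G)\big)-m .
\]
The matrix $N^*(I+G)$ has positive eigenvalues and $x-\ln x-1\ge0$, so $\Phi\ge0$.

\begin{lemma}\label{lem:learn}
For every comparator, Step 7 changes $\Phi$ by at most
\[
\eta\,\frac{a^TN^*a}{a^TNa}-\ln(1+\eta).
\]
Moreover, at the start of every round, $\norm{h_j}^2=P_{jj}\le\eta q_j/c$ for all $j$.
\end{lemma}
\begin{proof}
We have $\det(I+G')=(1+\eta)\det(I+G)$, so $\Phi(G')-\Phi(G)$ equals the displayed expression. It remains to show that shrinking does not increase $\Phi$. Let $(g_\ell,v_\ell)$ be the eigenpairs of $G'$. For $0<x<\nu$ other than an eigenvalue,
\[
\frac{d}{dx}\Phi\big((G'-xI)_+\big)
=\sum_{\ell:\,g_\ell>x}v_\ell^T(I-N^*)v_\ell-\sum_{\ell:\,g_\ell>x}\frac{g_\ell-x}{1+g_\ell-x}.
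\]
The first sum is at most $\tr(I-N^*)\le k$. The second exceeds $k$ by the minimality of $\nu$. This proves the first claim.

By the Sherman--Morrison formula, replacing $G$ with $G'$ adds $\frac{\eta}{1+\eta}\cdot\frac{Naa^TN}{a^TNa}$ to $P$. Since $\norm{Na}^2\le a^TNa$, this adds at most $\eta\pi_j$ to $P_{jj}$. Shrinking only decreases $P$ in the PSD order. Meanwhile $q_j$ grows by $c\pi_j$, so the second claim follows by induction.
\end{proof}

\subsection{Fitting the Rows}

We first analyze Step 2 as if the subspace were fixed in advance.

\begin{lemma}\label{lem:reg}
Fix $G$, a row $a_i$, and a list of distributions on $[m]$. Let $q$ be $c$ times their sum, and suppose $\norm{h_j}^2\le\eta q_j/c$ for all $j$. Let $J_i$ consist of $c$ draws from each distribution, all independent. Then the check fails with probability at most $re^{-c/(8\eta)}$, and
\[
\E\norm{z_i-H^Ta_i}^2\le\frac{4\eta}{c}\,a_i^TNa_i .
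\]
\end{lemma}
\begin{proof}
Column $j$ appears $q_j$ times in expectation, and $h_j=0$ whenever $q_j=0$. Hence $\E K_i=I$. The fixed part $I-H^TH=\mathrm{diag}(1-f_\ell)$ is PSD, and each random term has norm at most $\eta/c$. Fact~\ref{fact:chernoff} gives the first claim.

After a failed check the error is zero. Otherwise, let $z^*=H^Ta_i$ and $y=Na_i=a_i-Hz^*$. Then $H^Ty=(I-H^TH)z^*$, so
\[
K_i(z_i-z^*)=\sum_{j\in J_i}\frac{h_jy_j}{q_j}-H^Ty .
\]
The right side is a sum of independent vectors minus its mean. Its expected squared norm is at most
\[
\sum_{j:\,q_j>0}\frac{\norm{h_j}^2y_j^2}{q_j}\le\frac\eta c\norm{Na_i}^2\le\frac\eta c\,a_i^TNa_i .
\]
Finally, $\norm{K_i^{-1}}_2\le2$ when the check passes.
\end{proof}

In the algorithm, the subspace depends on the samples. The next lemma shows that this does no harm. Let $N_t$ be the value of $N$ in round $t$, and let $e_{it}=\norm{z_i-H^Ta_i}^2$ in that round.

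\begin{lemma}\label{lem:loo}
For every $i$ and $t$, we have $\E\big[e_{it}/(a_i^TN_ta_i)\big]\le4\eta/c$. The probability that row $i$ has a failed check in round $t$ is at most $Te^{-c/(8\eta)}$.
\end{lemma}
\begin{proof}
Fix independent random seeds for all steps in advance, with separate seeds for each probe and for each row's draws in Step 6. Implement Step 5 by giving each probe an independent standard exponential variable and choosing the probe that maximizes its value divided by that variable. This chooses a probe with probability proportional to its value, and almost surely there are no ties.

Define an auxiliary run with the same seeds, in which every probe that falls in row $i$ is given value zero. In that run, row $i$ is never selected and $b_i$ does not affect any update. Hence its sequence of matrices $G$ and distributions $\pi$ is independent of the Step 6 seeds of row $i$. Condition on all other seeds. By Lemmas~\ref{lem:learn} and~\ref{lem:reg}, and since $r\le T$, both claims hold in the auxiliary run.

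The two runs have the same state until the real run first selects row $i$. Indeed, if they agree at the start of a round, then their probes outside row $i$ have equal values. If the real winner lies outside row $i$, it also wins in the auxiliary run. If the real run has no winner, neither does the auxiliary run.

Once the real run has selected row $i$, it has $e_{it}=0$ and makes no further checks for that row. Thus both $e_{it}/(a_i^TN_ta_i)$ and the indicator of a failed check are bounded pointwise by their auxiliary values.
\end{proof}

\subsection{Finding a Good Candidate}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
Assume $A\ne0$. Let $Q\in\R^{m\times k}$ contain the top $k$ right singular vectors of $A$, and use the comparator $N^*=I-(1-\zeta)QQ^T$. Then
\[
\Phi(0)\le k\ln(1/\zeta),\qquad
\sum_ia_i^TN^*a_i\le\Lambda:=\OPT+\zeta\fs A .
\]
Let $\lambda=\Lambda/(1-\eta)$. Let $\mathcal E_t$ be the event that the first $t$ scores all exceed $\lambda$, with $\Pr[\mathcal E_0]=1$. We show that $\mathcal E_T$ is unlikely.

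Condition on everything before Step 3 of round $t$. The vector $a_i-b_i$ is the orthogonal sum of
\[
a_i-\sum_{\ell\in S}u_\ell u_\ell^Ta_i
\qquad\text{and}\qquad
\sum_{\ell\in S}\frac{(H^Ta_i-z_i)_\ell}{\sqrt{f_\ell}}\,u_\ell .
\]
Since $\Pr[\ell\in S]=f_\ell$,
\begin{equation}\label{eq:rowloss}
\E_S\norm{a_i-b_i}^2=a_i^TN_ta_i+e_{it}.
\end{equation}

Let $y_{it}=a_i^TN^*a_i/(a_i^TN_ta_i)$. Let $Y_t$ be this ratio for the selected row, or zero if no row is selected. If $\bar w_t>\lambda$, then a probe of value $w$ is chosen with probability $w/(M\bar w_t)\le w/(M\lambda)$. Summing over the $M$ probes and using~\eqref{eq:rule},
\[
\E\big[\one\{\bar w_t>\lambda\}\,Y_t\ \big|\ B_t,\text{ the past}\big]\le\frac1\lambda\sum_iy_{it}\norm{a_i-b_i}^2 .
\]
Now average over $S$ using~\eqref{eq:rowloss}, multiply by $\one_{\mathcal E_{t-1}}$, and take expectations. By Lemma~\ref{lem:loo},
\begin{equation}\label{eq:drift}
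\E[\one_{\mathcal E_t}Y_t]
\le\frac1\lambda\sum_ia_i^TN^*a_i\left(\Pr[\mathcal E_{t-1}]+\E\frac{e_{it}}{a_i^TN_ta_i}\right)
\le(1-\eta)\left(\Pr[\mathcal E_{t-1}]+\frac{4\eta}{c}\right).
\end{equation}

The events $\mathcal E_t$ are decreasing, and on $\mathcal E_t$ round $t$ performs an update. Lemma~\ref{lem:learn} and $\Phi\ge0$ therefore give
\[
0\le\Phi(0)+\sum_{t=1}^T\one_{\mathcal E_t}\big(\eta Y_t-\ln(1+\eta)\big).
\]
Put $\Sigma=\sum_{t=1}^T\Pr[\mathcal E_t]$, so that $\sum_{t=1}^T\Pr[\mathcal E_{t-1}]\le\Sigma+1$. Taking expectations and applying~\eqref{eq:drift},
\[
\big(\ln(1+\eta)-\eta(1-\eta)\big)\Sigma\le\Phi(0)+1+\frac{4\eta^2T}{c}.
\]
The coefficient of $\Sigma$ is at least $\eta^2/2$. Hence
\begin{equation}\label{eq:stop}
\Pr[\mathcal E_T]\le\frac\Sigma T\le\frac{2(\Phi(0)+1)}{\eta^2T}+\frac8c\le0.004 .
\end{equation}

By Lemma~\ref{lem:tail} and a union bound, except with probability $0.001$, every round has $\bar w_t\ge(1-\eta)\tm_\delta(w_{B_t})$. If this holds and $\mathcal E_T$ does not occur, the output satisfies
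\[
\tm_\delta(w_B)\le\frac{\Lambda}{(1-\eta)^2}\le(1+\epsilon)\Lambda\le(1+\epsilon)\OPT+\xi\fs A .
\]
By Lemma~\ref{lem:loo}, some check fails with probability at most $nT^2e^{-c/(8\eta)}\le0.001$. If none fails, each round reads at most $m+cn+M$ entries.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Suppose $\log(1/\xi)\le k^3$. Apply Theorem~\ref{thm:master} with the uniform rule and $\delta=s/(nm)$, aborting if a check fails. Inequality~\eqref{eq:trim} gives~\eqref{eq:main}, and the values of $T,c,M$ give the query bound. We store $G$ in factored form, with rank at most $T$. Each row solves a system of size at most $T$ using at most $cT$ samples, and each probe takes $O(k)$ time. This gives the running time.

For smaller $\xi$, use the algorithm of Appendix~\ref{app:exact}, which achieves $\xi=0$. \qed

\section{Distance Matrices}

In this section we prove Theorem~\ref{thm:dist}. We need only a known entrywise bound of the form
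\[
A_{ij}^2\le W_{ij}:=\alpha_i+\beta_j,\qquad\alpha_i,\beta_j\ge0 .
\]
Let $W_i=\sum_jW_{ij}$ and $\tau=4\sum_iW_i$. For entries in $[-1,1]$, take $W_{ij}=1$, so $\tau=4nm$. For a distance matrix, read a uniformly random row $i^*$ and column $j^*$. By the triangle inequality we may take
\[
W_{ij}=3\big(A_{ij^*}^2+A_{i^*j^*}^2+A_{i^*j}^2\big).
\]
Then $\E\tau=36\fs A$, so $\tau\le3600\fs A$ with probability $0.99$. In both cases it suffices to obtain error $(1+20\epsilon)\OPT+20\delta\tau$, and then scale $\epsilon$ and $\delta$ by constants. We assume $\tau>0$, since otherwise $A=0$.

\paragraph{A constant-factor approximation.}
Define a probing rule with $\rho_i=4W_i/\tau$. Given $i$ and $b$, let $\bar b$ be the projection of $b$ onto the ball of radius $\sqrt{W_i}$ about the origin. This ball contains $a_i$, so $\norm{a_i-\bar b}\le\norm{a_i-b}$. When $W_i>0$, draw $j$ with probability
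\[
\mu_j=\frac{W_{ij}+\bar b_j^2}{W_i+\norm{\bar b}^2},
\qquad\text{and return}\qquad
w(i,b)=\frac{(A_{ij}-\bar b_j)^2}{\rho_i\mu_j}.
\]
Rows with $W_i=0$ have $a_i=\bar b=0$ and are never probed. We have $\rho_i\E w(i,b)=\norm{a_i-\bar b}^2$, so~\eqref{eq:rule} holds. Also $w(i,b)\le2(W_i+\norm{\bar b}^2)/\rho_i\le\tau$.

Let $\delta_0=\min(\frac12,\delta/\epsilon)$. Apply Theorem~\ref{thm:master} with accuracy $1$ and with $\delta_0$ in place of both $\delta$ and $\xi$. Let $B$ be the output, let $\bar B$ have rows $\bar b_i$, and let $R=A-\bar B$. Rescaling rows does not increase rank, so $\fs R\ge\OPT$. Taking $\theta=\tau$ in the trimmed mean gives
\[
\fs R-\delta_0\tau\le2\OPT+\delta_0\fs A .
\]
Thus $\Delta:=\max(\fs R,\delta_0\tau)$ satisfies
\begin{equation}\label{eq:Delta}
\OPT\le\Delta\le2\OPT+2\delta_0\tau .
\end{equation}
Also $\Delta\le\tau$, since $\fs R=\E w_B$.

\paragraph{Two subspaces.}
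Probe $B$ repeatedly, and keep each probe with probability $w_B/\tau$. A probe lands on $(i,j)$ and is kept with probability $R_{ij}^2/\tau$. Stop after keeping $d$ probes or making $\lceil d/\delta_0\rceil$ probes, where $d=\lceil C_0(k/\epsilon)\ln(n+m)\rceil$ for a large constant $C_0$. Read the row and column of each kept probe.

Let $Y$ be an orthonormal basis for the span of these rows and the rows of $\bar B$. Define $X$ likewise for columns. Each has at most $d+k$ columns.

\begin{lemma}\label{lem:spec}
Let $\gamma=\epsilon\Delta/k$. With probability at least $0.99$, both $\norm{A(I-YY^T)}_2^2$ and $\norm{(I-XX^T)A}_2^2$ are at most $\gamma$.
\end{lemma}
\begin{proof}
Consider the first $L=\lfloor d\tau/(200\Delta)\rfloor$ probes of an infinite independent sequence. We have $d\tau/(400\Delta)\le L\le d/\delta_0$. The expected number kept is at most $d/200$. So with probability at least $0.995$, the algorithm makes all $L$ of them.

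Let $r_i$ be the $i$th row of $R$. Let $Z$ be the sum of $\frac\tau L\,r_ir_i^T/\norm{r_i}^2$ over the kept probes among these $L$, where $i$ is the row of the probe. Then $\E Z=R^TR$. Apply Fact~\ref{fact:chernoff} to $Z+\gamma I$, conjugated by $(R^TR+\gamma I)^{-1/2}$, with $\beta=\tau/(L\gamma)$. Since $1/\beta\ge d\epsilon/(400k)$, with probability at least $0.999$,
\[
Z+\gamma I\succeq\tfrac12(R^TR+\gamma I).
\]
If $Y^Tv=0$, then $\bar Bv=0$ and $Zv=0$. Therefore $\norm{Av}^2=\norm{Rv}^2\le\gamma\norm v^2$. The argument for $X$ is the same.
\end{proof}

\paragraph{Reducing the rank.}
Let $C=X^TAY$ have size $d_1\times d_2$. (If $d_1d_2=0$, the matrices below are empty and the output is zero.) Lemma~\ref{lem:spec} and two applications of Weyl's inequality give
\[
\sigma_\ell(C)^2\ge\sigma_\ell(AY)^2-\gamma\ge\sigma_\ell(A)^2-2\gamma .
\]
Hence $\fs A-\fs{C_k}\le\OPT+2\epsilon\Delta$. Also $\sigma_\ell(C)\le\sigma_\ell(A)$, so $\fs{C-C_k}\le\OPT\le\Delta$.

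Let $x_i^T$ and $y_j^T$ be the rows of $X$ and $Y$. Draw $\lceil100d_1d_2/\epsilon^2\rceil$ independent entries with probabilities $p_{ij}=\norm{x_i}^2\norm{y_j}^2/(d_1d_2)$. Let $\hat C$ be $X^T\bar BY$ plus the average of the matrices $R_{ij}x_iy_j^T/p_{ij}$. Each of these has mean $X^TRY$ and expected squared Frobenius norm at most $d_1d_2\fs R$. By Markov's inequality, $\fs{\hat C-C}\le\epsilon^2\Delta$ with probability $0.99$. In that case, by the optimality of $\hat C_k$,
\[
\norm{C-\hat C_k}_F\le\norm{C-\hat C}_F+\norm{\hat C-C_k}_F\le\norm{C-C_k}_F+2\epsilon\sqrt\Delta .
\]
We output $X\hat C_kY^T$. By the Pythagorean theorem and~\eqref{eq:Delta},
\begin{align*}
\fs{A-X\hat C_kY^T}
&=\fs A-\fs C+\fs{C-\hat C_k}\\
&\le\fs A-\fs{C_k}+8\epsilon\Delta\\
&\le\OPT+10\epsilon\Delta\ \le\ (1+20\epsilon)\OPT+20\delta\tau .
\end{align*}

\paragraph{Proof of Theorem~\ref{thm:dist}.}
The error bound was just shown, and the failure probabilities sum to at most $0.04$. The three stages read $\tilde O((n+m+1/\delta_0)k)$, $O(d(n+m+1/\delta_0))$ and $O(d^2/\epsilon^2)$ entries. These sum to the claimed bound.

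For the running time, the only additional task is to draw $j$ in proportion to $\bar b_j^2$, where $\bar b=\sum_{\ell\in S}g_\ell u_\ell$. Draw $\ell$ in proportion to $g_\ell^2$, draw $j$ in proportion to $(u_\ell)_j^2$, and accept with probability $\bar b_j^2/\big(k\sum_{\ell\in S}g_\ell^2(u_\ell)_j^2\big)$. This takes $k$ trials in expectation and reads no entries. \qed

\section{Lower Bound}

We prove Theorem~\ref{thm:lb} with two hard distributions. By Yao's principle, for each of them we may fix a deterministic algorithm that makes at most $q$ queries and succeeds with probability at least $2/3$. Call an entry \emph{wrong} if $|A_{ij}-B_{ij}|\ge\frac12$. Whatever $B_{ij}$ is, it is wrong for at least one of the values $1$ and $2$.

\paragraph{Repeated columns.}
Split the columns into $k$ groups, each of size at least $m/(2k)$. For each row and group, fill the corresponding cell with one independent uniform value from $\{1,2\}$. The rank is at most $k$.

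If $q\le nk/2$, the unqueried cells contain at least $nm/4$ entries. Conditioned on the answers, their values are still uniform. Each of these entries is wrong either before or after flipping all unqueried cells. So with probability at least $1/2$, at least $nm/8>2s$ entries are wrong. Hence $q>nk/2$, and by transposition $q>mk/2$.

\paragraph{Hidden rectangles.}
Let $r=k-1$ and $b=\lceil5s/r\rceil$. Form $r$ disjoint groups of $h=\lfloor n/r\rfloor\ge n/(2r)$ rows each. Since $s\le nm/20$, we have $b\le hm$. Put $b_2=\min(b,m)$ and $b_1=\lceil b/b_2\rceil$, so that $b_1\le h$ and $b\le b_1b_2\le2b$. Each group contains
\[
L=\lfloor h/b_1\rfloor\lfloor m/b_2\rfloor\ge\frac{nm}{16rb}
\]
disjoint $b_1\times b_2$ rectangles. Mark one uniformly at random in each group, independently. Set the marked entries to $2$ and all others to $1$. The rank is at most $r+1=k$.

We claim that $q>rL/50$. If $L<50$, this follows from $q>nk/2$. So suppose $L\ge50$ and $q\le rL/50$. Call a group \emph{exposed} once the algorithm has queried its marked rectangle or at least $L/2$ of its rectangles. A query in an unexposed group finds the marked rectangle with probability at most $2/L$. At most $2q/L$ groups receive $L/2$ queries. The expected number of exposed groups is therefore at most $4q/L\le4r/50$.

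Condition on the final answers. In an unexposed group, the marked rectangle is uniform among more than $L/2$ possibilities. Any two possibilities differ in at least $2b$ entries, so at most one of them leaves fewer than $b$ wrong entries in the group. The expected number of groups with fewer than $b$ wrong entries is thus at most $4r/50+2r/L\le6r/50$.

By Markov's inequality, with probability greater than $1/2$, at least $r/2$ groups have at least $b$ wrong entries each. That makes at least $rb/2>2s$ wrong entries, a contradiction. Hence
\[
q>\frac{rL}{50}\ge\frac{nm}{800b}=\Omega\big(\min\{nm,\ knm/s\}\big).
\]
Together with the first distribution, this proves Theorem~\ref{thm:lb}. \qed

\appendix

\section{Removing the Additive Term}\label{app:exact}

We prove Theorem~\ref{thm:main} for $\xi=0$, using the uniform rule with $\delta=s/(nm)$ throughout. The factor $\log(1/\xi)$ in Section~\ref{sec:alg} pays for learning directions of $A$ that are much larger than $\sqrt{\OPT}$. Here we find such directions by pivoting, and start Algorithm~\ref{alg:main} from them. If it discovers another one, we pivot again.

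\subsection{A Warm Start}

Let $X$ consist of at most $k$ distinct rows of $A$, and let $\theta>0$ and $\kappa\ge2$. A \emph{warm run} is Algorithm~\ref{alg:main} with $\zeta=\epsilon/(n\kappa)$, started from $G_1=X^TX/\theta^2$. If $G_1\ne0$, then before the first round we perform the sampling in Step 6 $\lceil k/\eta\rceil$ times, with $\pi_j=P_{jj}/\tr P$. Call row $i$ \emph{tame} if
\[
a_i^T(I+G_1)^{-1}a_i\le\kappa\,\OPT .
\]

\begin{lemma}\label{lem:warm}
Suppose $\theta^2\ge\OPT>0$. With probability at least $1/2$, a warm run has no failed check, and it either selects a row that is not tame or produces a score of at most $(1+\epsilon)\OPT/(1-\eta)$.
\end{lemma}
\begin{proof}
Initially $\tr P\le k$, so the preliminary sampling ensures $P_{jj}\le\eta q_j/c$. Lemmas~\ref{lem:learn}--\ref{lem:loo} remain valid, with the rank bound $2T$ in place of $T$.

Let $Q$ contain the top $k$ right singular vectors of $A$, and put $D=Q^T(I+G_1)Q\succeq I$. Use the comparator
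\[
N^*=I-QQ^T+\zeta\,QD^{-1}Q^T .
\]
Since $\fs{X(I-QQ^T)}\le\OPT\le\theta^2$, we have
\[
\tr\big(N^*(I+G_1)\big)\le(m-k)+1+\zeta k\le m+1 .
\]
By interlacing, $\det D\le\det(I+G_1)$, so $\det(N^*(I+G_1))\ge\zeta^k$. Thus $\Phi(G_1)\le1+k\ln(1/\zeta)$.

Next, $QD^{-1}Q^T\preceq(I+G_1)^{-1}$, because conjugating the left side by $(I+G_1)^{1/2}$ gives an orthogonal projection. Therefore
\[
\sum_{i\text{ tame}}a_i^TN^*a_i\le\OPT+\zeta n\kappa\,\OPT=(1+\epsilon)\OPT=:\Lambda .
\]
Let $\lambda=\Lambda/(1-\eta)$. Let $\mathcal E_t$ be the event that each of the first $t$ rounds has score above $\lambda$ and selects a tame row. Then~\eqref{eq:drift} holds with its sum restricted to tame rows. The derivation of~\eqref{eq:stop} gives $\Pr[\mathcal E_T]\le0.006$. A check fails with probability at most $0.002$.
\end{proof}

\subsection{Finding the Large Directions}

\begin{fact}[barycentric spanners~\cite{AK08}]\label{fact:span}
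Given $p$ vectors in $\R^j$, one can find in time $p\cdot\poly(j)$ a linearly independent subset such that every given vector is a combination of its members with coefficients in $[-2,2]$.
\end{fact}

Set
\[
\Gamma=2\sqrt{mk},\qquad
\kappa_0=(2k+1)^2(4\Gamma)^{2k+2},\qquad
\kappa=(1+4knm)\kappa_0 .
\]
Maintain a set $\mathcal R$ of rows, initially empty, and let $A_{\mathcal R}$ be the submatrix they form. Perform $k+1$ phases. In each phase, do the following for every $j=0,\dots,k$.
\begin{enumerate}
\item[(a)] Let $\mathcal V$ be a top $j$-dimensional right singular subspace of $A_{\mathcal R}$. Apply Fact~\ref{fact:span} to the rows of an $m\times j$ basis matrix of $\mathcal V$. This gives a set $J$ of $j$ columns with $\norm v\le\Gamma\norm{v_J}$ for all $v\in\mathcal V$. Read these columns of $A$.
\item[(b)] Apply Fact~\ref{fact:span} to the rows of $A$ restricted to $J$. Read the chosen rows in full, and let $X$ be the matrix they form. We obtain vectors $g_i$ with entries in $[-2,2]$ such that $b_i=X^Tg_i$ agrees with $a_i$ on $J$. Record the matrix $B$ with these rows as a candidate.
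\item[(c)] Make $M$ probes of $B$, and let $\theta^2$ be its score. Read the row containing a probe of largest value.
\item[(d)] If $\theta>0$, perform $\lceil\log_2(1000(k+1)^2)\rceil$ independent warm runs with $X,\theta,\kappa$. Stop a run if a check fails. Record all scored candidates.
\end{enumerate}
At the end of the phase, add to $\mathcal R$ all rows read in (b) and (c) and all rows selected in (d). After the last phase, return a candidate of smallest score.

\begin{lemma}\label{lem:level}
There is always a phase and a value of $j$ for which $\theta^2\le nm\kappa_0\OPT$ and, if $\theta>0$, all rows selected in (d) are tame.
\end{lemma}
\begin{proof}
Put $\tau_\ell=(4\Gamma)^{k+1-\ell}\sqrt{\OPT}$ for $1\le\ell\le k+1$. Define the \emph{level} of $\mathcal R$ as the largest such $\ell$ with $\sigma_\ell(A_{\mathcal R})>\tau_\ell$, or zero if there is none. Adding rows cannot decrease the level. The level is at most $k$, since $\sigma_{k+1}(A_{\mathcal R})\le\sigma_{k+1}(A)\le\sqrt{\OPT}$.

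So in some phase the level stays at a value $j$. Consider steps (a)--(d) for this phase and this $j$. Let $\mathcal R'$ be the set at the end of the phase, and let $\mathcal V'$ be a top $j$-dimensional right singular subspace of $A_{\mathcal R'}$. Since $\sigma_{j+1}(A_{\mathcal R'})\le\tau_{j+1}$, every vector $A_{\mathcal R'}^Tx$ is within distance $\tau_{j+1}\norm x$ of $\mathcal V'$.

Suppose $j\ge1$. A unit vector in $\mathcal V$ equals $A_{\mathcal R}^Tx$ with $\norm x\le1/\sigma_j(A_{\mathcal R})$. It is therefore within $\tau_{j+1}/\sigma_j(A_{\mathcal R})\le1/(4\Gamma)$ of $\mathcal V'$. The two subspaces have equal dimension, so every unit vector $v'\in\mathcal V'$ is also within $1/(4\Gamma)$ of some $v\in\mathcal V$. As $\norm v\ge3/4$, we get $\norm{v'_J}\ge3/(4\Gamma)-1/(4\Gamma)$. Thus
\begin{equation}\label{eq:dominant}
\norm{v'}\le2\Gamma\norm{v'_J}\qquad\text{for all }v'\in\mathcal V' .
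\end{equation}
This is trivially true for $j=0$ as well.

Now let $i\in\mathcal R'$. The rows of $X$ also belong to $\mathcal R'$, so we can write $a_i-b_i=v'+e$ with $v'\in\mathcal V'$ and $\norm e\le(2k+1)\tau_{j+1}$. Since $a_i-b_i$ vanishes on $J$, inequality~\eqref{eq:dominant} gives $\norm{v'}\le2\Gamma\norm e$. Hence
\[
\norm{a_i-b_i}^2\le\kappa_0\OPT\qquad\text{for all }i\in\mathcal R' .
\]
Applying this to the row read in (c) gives $\theta^2\le nm\kappa_0\OPT$. If $\theta>0$, then for every $i\in\mathcal R'$,
\[
a_i^T(I+G_1)^{-1}a_i=\min_g\big(\norm{a_i-X^Tg}^2+\theta^2\norm g^2\big)\le\kappa_0\OPT+4k\theta^2\le\kappa\,\OPT .
\]
All rows selected in (d) lie in $\mathcal R'$, so they are tame.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main} for $\xi=0$.}
With probability at least $0.999$, every execution of (d) with $\theta^2\ge\OPT>0$ includes a run that satisfies the conclusion of Lemma~\ref{lem:warm}. Assume this, and consider the phase and index from Lemma~\ref{lem:level}.

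If $\theta^2\le\OPT$, the candidate from (b) has score at most $\OPT$. This case includes $\OPT=0$. Otherwise $\theta^2>\OPT>0$ and all selected rows are tame, so some warm run produces a score of at most $(1+\epsilon)\OPT/(1-\eta)$.

Increase $M$ by a factor of $O(\log(k+1))$, which does not affect the preceding arguments. By Lemma~\ref{lem:tail}, with probability at least $0.999$ every recorded candidate has score at least $1-\eta$ times its trimmed mean. By~\eqref{eq:trim}, the output then satisfies
\[
\norm{A-B}_{F,-s}^2\le\frac{1+\epsilon}{(1-\eta)^2}\,\OPT\le(1+\epsilon)^2\OPT .
\]
Scaling $\epsilon$ by a constant gives~\eqref{eq:main} with $\xi=0$.

Since $\ln\kappa=O(k\log(2nm))$, each warm run has $T=\tilde O(k^2/\epsilon^2)$ rounds. There are $\tilde O(k^2)$ runs, and they dominate the cost of (a)--(c). The total number of queries is
\[
\tilde O\left(\Big(n+m+\frac{nm}{\epsilon s}\Big)\frac{k^4}{\epsilon^2}\right).
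\]
The set $\mathcal R$ has size $\tilde O(k^4/\epsilon^2)$, so the running time is $\tilde O(n+m+nm/s)\cdot\poly(k,1/\epsilon)$. \qed

\end{document}
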